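\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{cy}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newcommand{\iv}{^{-1}}
\newcommand{\Wr}{\mathbin{\mathrm{Wr}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\BB}{\mathfrak B}
\newcommand{\VV}{\mathfrak V}
\newcommand{\WW}{\mathfrak W}
\newcommand{\CC}{\mathcal C}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bt}{\mathbf t}
\newcommand{\bl}{\mathbf l}

\begin{document}
\title{Higman embeddings into finitely presented periodic and torsion-by-cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group is a subgroup of a finitely presented periodic group if and only if it is recursively presented and periodic. The analogous statements hold for groups without free non-cyclic subgroups and for groups satisfying a non-trivial identity. For every $m$, odd or even, all recursively presented groups of exponent $m$ lie in one finitely presented periodic group, and in one finitely presented (finite exponent)-by-cyclic group.
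\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Short history of the problem}

Von Neumann's problem asked whether a non-amenable group must have a free non-cyclic subgroup. Ol'shanskii \cite{Ol80} answered it negatively, and Adian \cite{Ad82} proved that the free Burnside groups $B(d,e)$, with $d\ge2$ and $e\ge665$ odd, are non-amenable. The first finitely presented counterexamples are due to Ol'shanskii and Sapir \cite[Theorem 1.1]{OS}. For every large odd $e$ they found a finitely presented group that contains $B(2,e)$ and is an ascending HNN extension of a finitely generated group of exponent $e$. Ivanov \cite{Iv} gave a shorter construction for odd $e>10^{78}$. Torsion-free counterexamples were found by Lodha and Moore \cite{LM}, and by the recent preprint \cite{OAF} Thompson's group $F$ is another one.

The groups in \cite{OS,Iv} have infinite cyclic quotients. Infinite finitely presented periodic groups appeared only in 2026. The group of OpenAI's preprint \cite[Theorem 1.1 and its corollary]{OA} is a Steinberg group over an $\mathbb F_2$-algebra. It is finitely presented and periodic, has property (T), and is non-amenable. We know of no earlier example of a finitely presented periodic group with an infinite finitely generated subgroup of finite exponent.

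It is natural to ask which groups are subgroups of such examples. Higman's theorem \cite{Hi} does not tell us, because, as noted in \cite{OS}, its proofs create free subgroups. Olshanskii \cite{Ol20} proved a version of Higman's theorem in Burnside varieties of large odd exponent, where the overgroup is finitely presented modulo the Burnside identity. Our main result concerns ordinary finite presentations.

\begin{theo}\label{main}
Let $K$ be a finitely generated recursively presented group.
\begin{enumerate}
\item If $K$ is periodic, then it embeds in a finitely presented non-amenable periodic group.
\item If $K$ has no free non-cyclic subgroups, then it embeds in a finitely presented group without free non-cyclic subgroups.
\item If $K$ satisfies a non-trivial identity, then it embeds in a finitely presented group satisfying a non-trivial identity.
\end{enumerate}
\end{theo}

In each part the assumptions on $K$ are also necessary. For groups of finite exponent we can say more. Throughout the paper $q$ is a fixed sufficiently large odd number, and $n=q^7$.

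\begin{theo}\label{exp}
For every $m\ge1$ there are finitely presented non-amenable groups $\mathcal G_1$ and $\mathcal G_2$ satisfying the following conditions.
\begin{enumerate}
\item Each of them contains every recursively presented group of exponent $m$, in particular all the groups $B(d,m)$.
\item $\mathcal G_1$ is an ascending HNN extension of a finitely generated group of exponent $mn$, so it satisfies the identity $[x,y]^{mn}=1$.
\item $\mathcal G_2$ is periodic.
\end{enumerate}
If $m$ is a sufficiently large odd number, then $mn$ can be replaced by $m$.
\end{theo}

Thus $\mathcal G_1$ extends the theorem of \cite{OS} to subgroups of every exponent, and $\mathcal G_2$ removes the infinite cyclic quotient. (For large odd $m$ the existence of $\mathcal G_1$ follows quickly from \cite{OS} and \cite{Ol20}.)

One would like to have both properties at once, that is, an infinite finitely presented group of finite exponent. We do not construct such a group, and as far as we know its existence is still open. We do show that one non-amenable example would be enough for a full embedding theorem.

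\begin{cy}\label{cond}
A finitely presented non-amenable group of finite exponent exists if and only if every finitely generated recursively presented group of finite exponent embeds in a finitely presented group of finite exponent.
\end{cy}

\subsection{Embeddings with a prescribed quotient}

The results above follow from two theorems proved in Sections 2--5. Let $\BB_e$ be the variety of groups satisfying $x^e=1$. For a variety $\VV$, the product $\VV\BB_e$ consists of the groups $L$ with $L^e\in\VV$, where $L^e$ is generated by all $e$-th powers. We call a variety $\WW$ \emph{suitable} in two cases:
\begin{itemize}
\item $\WW=\BB_e$, where $e$ is a sufficiently large odd number;
\item $\WW=\VV\BB_n$, where $\VV$ is defined by a recursively enumerable set of identities.
\end{itemize}
In both cases the identities of $\WW$ are recursively enumerable.

A \emph{section} of a group is a quotient of a subgroup. We say that a group $N$ is \emph{dominated} by $K$ if for all $u_1,u_2\in N$ there is $m\ge1$ such that $\la u_1^m,u_2^m\ra$ is a section of a finite direct power of $K$.

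\begin{theo}\label{quot}
Let $\Gamma$ be either $\mathbb Z$ or $\Pi\times\Pi$, where $\Pi$ is any finitely presented non-amenable group. Let $K$ be a finitely generated recursively presented group.
\begin{enumerate}
\item There is a finitely presented group $N\rtimes\Gamma$ such that $K\le N$ and $N$ is dominated by $K$.
\item If $K$ belongs to a suitable variety $\WW$, then there is a finitely presented group $N\rtimes\Gamma$ such that $K\le N$ and $N\in\WW$.
\end{enumerate}
For $\Gamma=\mathbb Z$ these groups are ascending HNN extensions of finitely generated subgroups of $N$.
\end{theo}

\begin{theo}\label{univ}
Every suitable variety $\WW$ has a finitely generated recursively presented member that contains every recursively presented group of $\WW$.
\end{theo}

Let us deduce the results of Section 1.1. A group dominated by a periodic group is periodic. So Theorem \ref{quot}(1), with the group of \cite{OA} as $\Pi$, gives Theorem \ref{main}(1). The absence of free non-cyclic subgroups is inherited by sections and extensions, and hence passes from $K$ to any group dominated by $K$. So Theorem \ref{quot}(1) with $\Gamma=\mathbb Z$ gives Theorem \ref{main}(2). For Theorem \ref{main}(3) use Theorem \ref{quot}(2), with $\Gamma=\mathbb Z$ and with $\VV$ defined by one non-trivial identity of $K$.

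For Theorem \ref{exp} take $\WW=\BB_m\BB_n$, or $\WW=\BB_m$ if $m$ is large and odd. Apply Theorem \ref{quot}(2) to the group given by Theorem \ref{univ}, first with $\Gamma=\mathbb Z$ and then with $\Pi$ from \cite{OA}. Both resulting groups contain $B(2,n)$ or $B(2,m)$ respectively, so they are non-amenable by \cite{Ad82}. In Corollary \ref{cond}, one implication is Theorem \ref{quot}(2) and the other follows from \cite{Ad82}.

The preprint \cite{OA} is used only to supply $\Pi$ in Theorem \ref{main}(1) and in $\mathcal G_2$.

\subsection{The scheme of the proof and the plan of the paper}

We use the embedding theorems of \cite{OS,Ol20} as black boxes and need no van Kampen diagrams. Section 2 states these theorems and gives a variant of the wreath product embedding of B.~H.~Neumann and H.~Neumann \cite{NN}.

Section 3 constructs a Higman embedding whose relations can be satisfied in an iterated wreath product of $K$ with groups of fixed finite exponent. In Section 4 we deduce that two kinds of classes are closed under Higman embeddings in a strong sense. The first kind consists of the suitable varieties. The second consists of certain classes of groups dominated by $K$. For these we use a length reduction argument of the type introduced by Aleshin \cite{Al} and Grigorchuk \cite{Gr}.

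Section 5 finishes the proof. For $\Gamma=\mathbb Z$ we use the device of \cite{OS}: a stable letter conjugates the whole finitely presented group into a subgroup whose relations are under control. To do without an element of infinite order, we split each generator into commuting pieces and send different pieces in different directions of $\Pi\times\Pi$. Infinitely many commutation relations then have to be derived from finitely many. The induction that does this is a non-commutative relative of Baumslag's argument \cite{Ba}, and it is where the non-amenability of $\Pi$ is needed.

\section{Burnside groups and wreath products}

Groups act on the right, and $x^y=y\iv xy$. A group has exponent $e$ if it satisfies $x^e=1$. We write r.e.\ for recursively enumerable. A recursively presented group has at most countably many generators and an r.e.\ set of relators. A sequence of elements \emph{satisfies} a set of words if all these words vanish on it.

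\subsection{Higman embeddings in Burnside varieties}

A subgroup $L\le L'$ is a \emph{CEP-subgroup} if every normal subgroup of $L$ is the intersection of $L$ with a normal subgroup of $L'$. This relation is transitive. It is preserved when $L$ and $L'$ are factored by the normal closures of the same subset of $L$. For every sufficiently large odd $e$ the following results are known.
\begin{itemize}
\item[(B1)] $B(2,e)$ is infinite and has solvable word problem \cite{Ad79}.
\item[(B2)] For some $s$, a computable sequence of words freely generates a CEP-subgroup $B(\infty,e)$ of $B(s,e)$ \cite[Theorem 4.4]{OS}.
\item[(B3)] Every finitely generated recursively presented group of exponent $e$ is a CEP-subgroup of a quotient of some $B(s,e)$ by finitely many relations \cite[Theorem 1.1, Proposition 1.5(1)]{Ol20}.
\item[(B4)] Every $B(s,e)$ is a subgroup of a finitely presented group $\mathcal H$ such that the map $B(s,e)\to\mathcal H/\mathcal H^e$ is a CEP-embedding \cite[Theorem 1.3]{OS}.
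\end{itemize}

We say that a variety $\WW$ has \emph{property} (H) if for every r.e.\ set $R$ of words in $\xi_1,\xi_2,\dots$ there are a finitely presented group $P$ and a computable sequence of words $\bar\xi_i$ in its generators such that:
\begin{itemize}
\item[(H1)] the sequence $(\bar\xi_i)$ satisfies $R$ in $P$;
\item[(H2)] if $L\in\WW$ is countable and a sequence $(k_i)$ in $L$ satisfies $R$, then there are a countable group $L^+\ge L$ in $\WW$ and a homomorphism $P\to L^+$ with $\bar\xi_i\mapsto k_i$.
\end{itemize}

\begin{lm}\label{HB}
For sufficiently large odd $e$, the variety $\BB_e$ has property {\rm(H)}.
\end{lm}

\begin{proof}
Let $L_0$ be the group given in $\BB_e$ by the generators $\xi_i,\eta_i$ ($i\ge1$) and the relators $R$. By (B2) and (B3), $L_0$ is a CEP-subgroup of a quotient $E$ of some $B(s,e)$ by a finite set $R'$, and the $\xi_i$ are given by computable words. Let $P$ be the quotient of the group $\mathcal H$ from (B4) by $R'$. There is a homomorphism $E\to P$, which gives (H1). The composition $L_0\to P/P^e$ is a CEP-embedding. Given $L$, map $L_0$ onto $L$ by sending $\xi_i$ to $k_i$ and the $\eta_i$ onto $L$. This map extends to an epimorphism of $P/P^e$ onto a group containing $L$.
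\end{proof}

\subsection{Wreath products}

Let $U$ act on a set $\Omega$ with a base point. We put $K\Wr U=K^\Omega\rtimes U$, where $f^u(\omega)=f(\omega u\iv)$. For $k\in K$ and $X\subseteq\Omega$, let $k_X$ be the function equal to $k$ on $X$ and to $1$ elsewhere. \emph{We always identify $K$ with the group of functions supported at the base point.}

For $h=fu$ put $\omega h=\omega u$ and $h|_\omega=f(\omega)$. Then $(hh')|_\omega=h|_\omega\cdot h'|_{\omega h}$. So if $h$ is given as a word, we compute $h|_\omega$ by following a path from $\omega$ and multiplying the contributions of the letters.

Let $u_1,u_2\in K\Wr U$ and $\omega\in\Omega$. Let $e_j$ be the size of the $\la u_j\ra$-orbit of $\omega$, and put $v_j=u_j^{e_j}|_\omega$. We call $(v_1,v_2)$ the \emph{first return} of $(u_1,u_2)$ at $\omega$.

\begin{lm}\label{return}
Let $U$ have exponent $e$, let $m_1,m_2$ be multiples of $e$, and let $W$ be a word in two letters. Then $W(u_1^{m_1},u_2^{m_2})=1$ if and only if $W(v_1^{m_1/e_1},v_2^{m_2/e_2})=1$ for all first returns. If $u_j$ is given as a word, then each occurrence in it of a letter from $K$ contributes to $v_j$ at most once.
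\end{lm}

\begin{proof}
The element $u_j^{m_j}$ lies in $K^\Omega$, and its value at $\omega$ is $v_j^{m_j/e_j}$. In the path of $u_j^{e_j}$, a given occurrence is read at $e_j$ distinct points, and at most one of them is the base point.
\end{proof}

\subsection{Twelve generators}

Let $A=B(2,q)=\la a,b\ra$, acting on itself with base point $1$. Since $A$ is infinite and is generated by $a,b$ as a monoid, there are distinct elements $\epsilon_0=1,\epsilon_1,\dots$ with $\epsilon_{i+1}\in\{\epsilon_ia,\epsilon_ib\}$. For $s\in\{a,b\}$ put $E_s=\{\epsilon_i:\epsilon_{i+1}=\epsilon_is\}$. Then
\begin{equation}\label{ray}
E_a\sqcup E_b=\{1\}\sqcup E_aa\sqcup E_bb .
\end{equation}
(This is the familiar flow to infinity along a ray; compare \cite{BW}.)

Let $T=A\wr A$, acting on $A\times A$ with base point $(1,1)$. It has exponent $q^2$ and four generators. The generators $\bar a,\bar b$ multiply the first coordinate. The generators $a,b$ multiply the second coordinate of the points $(1,y)$ and fix all other points. Put $D=16n^2$. By (B1) we can compute words $\zeta_0=1,\zeta_1,\zeta_2,\dots$ in $\bar a,\bar b$ whose pairwise distances in $A$ exceed $D$.

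Let $k_1,k_2,\dots$ be a sequence in a group $K$. For $s\in\{a,b\}$ let $f_s\in K\Wr T$ be the function equal to $k_i$ on $\{\zeta_i\}\times E_s$, $i\ge1$, and to $1$ elsewhere. The \emph{code} of the sequence is the $12$-tuple $\bc$ formed by the elements $t,\ t^{f_a},\ t^{f_b}$, where $t\in\{a,b,\bar a,\bar b\}$. Its entries have order $q$.

\begin{lm}\label{code}
There is a computable sequence of words $w_1,w_2,\dots$ in $12$ letters such that $w_i(\bc)=k_i$ for the code $\bc$ of any sequence $(k_i)$.
\end{lm}

\begin{proof}
Put $s_i=s^{\zeta_i}$. Both $s_i$ and $s_i^{f_s}$ are words in $\bc$ that do not depend on the sequence. We have
$$s_i\iv s_i^{f_s}=(k_i\iv)_{\{\zeta_i\}\times E_ss}\,(k_i)_{\{\zeta_i\}\times E_s}.$$
By (\ref{ray}), the product of these two elements, for $s=a,b$, is $(k_i)_{\{(\zeta_i,1)\}}$. Conjugate it by $\zeta_i\iv$.
\end{proof}

\section{A Higman embedding into a wreath product}

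This section is devoted to the following statement.

\begin{prop}\label{machine}
Let $R$ be an r.e.\ set of words in $x_1,\dots,x_d$. There are a finitely presented group $P=\la x_1,\dots,x_r\ra$, $r\ge d$, and a group $U$ of exponent $q^4$ acting on a pointed set, with the following properties.
\begin{enumerate}
\item The tuple $(x_1,\dots,x_d)$ satisfies $R$ in $P$.
\item If $k_1,\dots,k_d\in K$ satisfy $R$, then there is a homomorphism $\pi:P\to(K\Wr A)\Wr U$ with $\pi(x_i)=k_i$ for $i\le d$. If $k_i^q=1$ for all $i$, then $\pi(x_j)^{q^3}=1$ for all $j\le r$.
\item Let $Y\subseteq K$. Let $u_1,u_2$ be words that consist in total of $\beta$ letters $\pi(x_j)^{\pm1}$ and $\alpha$ letters from $Y^{\pm1}$, and let $m_1,m_2$ be multiples of $q^5$. Suppose that
$$W(v_1^{m_1/e_1},v_2^{m_2/e_2})=1$$
for all divisors $e_1,e_2$ of $q^5$ and all words $v_1,v_2$ that consist in total of at most $5q^5\beta$ letters $k_i^{\pm1}$ and at most $\alpha$ letters from $Y^{\pm1}$. Then $W(u_1^{m_1},u_2^{m_2})=1$.
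\end{enumerate}
\end{prop}

\subsection{Reduction to central relations}\label{central}

Let $\bx=(x_1,\dots,x_d)$, and take two more copies $\bx_a=(x_{i,a})$ and $\bx_b=(x_{i,b})$. Write $\bt=(t_i)$ for the tuple $(\bx,\bx_a,\bx_b,a,b)$. Our first defining relations are the following.
\begin{itemize}
\item[(P1)] The entries of $\bx_a$ commute with those of $\bx_b$. Entries of different tuples among $\bx$, $(\bx_a)^a$, $(\bx_b)^b$ commute. For all $i$, $x_{i,a}x_{i,b}=x_i\,(x_{i,a})^a\,(x_{i,b})^b$.
\end{itemize}
They imply $u(\bx_a)u(\bx_b)=u(\bx)\,u(\bx_a)^a\,u(\bx_b)^b$ for every word $u$. Let $r_1,r_2,\dots$ be a computable list, with repetitions allowed, of the empty word and the words $u(\bx_a),u(\bx_b)$ for $u\in R$. \emph{Part 1 of the proposition will follow once every $r_j(\bt)$ commutes with all entries of $\bt$.}

For $K$ and $k_i$ as in part 2, put $K_1=K\Wr A$. Let $\bl=(l_i)$ be the tuple in $K_1$ obtained from $\bt$ by
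$$x_i\mapsto k_i,\qquad x_{i,s}\mapsto(k_i)_{E_s},\qquad a\mapsto a,\qquad b\mapsto b.$$
It satisfies all the $r_j$, and by (\ref{ray}) it satisfies (P1).

\subsection{Marked paths}

Let $\Lambda=A\times A$ with the standard generators $a_1,b_1,a_2,b_2$. Let $\tilde\Lambda=F(a_1,b_1)\times F(a_2,b_2)$ be the corresponding product of free groups. Choose a computable sequence of integers with
$$\rho_j>|r_j|\quad\text{and}\quad \rho_j>\rho_i+|r_i|+|r_j|\ \text{ for } i<j .$$
By (B1) we can compute a geodesic word $\gamma_j$ of length $\rho_j$ in $A$. Let $\gamma_{j,1},\gamma_{j,2}$ be its copies in the two factors. In the Cayley graph of $\Lambda$, let $p_j$ and $p_j'$ be the paths from $1$ labelled by $\gamma_{j,1}\gamma_{j,2}$ and $\gamma_{j,2}\gamma_{j,1}$.

We \emph{mark} the first $|r_j|$ edges of the second half of $p_j$ by the letters of $r_j$. All other edges of $p_j$ and $p_j'$ get the mark $1$. Edges are counted with multiplicity, once for each path containing them. The \emph{type} of an edge is the pair $\tau=(\lambda,y)$ of its label and its mark. There are finitely many types. Let $Z$ be the set of vertices of all these paths.

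The $i$-th vertex of the second half of $p_j$ is called \emph{active} if $0<i<|r_j|$. At this vertex let $g(z)\in K_1$ be the value on $\bl$ of the prefix of $r_j$ of length $i$. At all other $z\in\Lambda$ put $g(z)=1$.

\begin{lm}\label{gauge}
{\rm(a)} If an edge of type $(\lambda,y)$ starts at $z$, then $g(z\lambda)=g(z)y(\bl)$.

{\rm(b)} If $z,z'\in Z$, then $g(z)\iv g(z')$ is a product of at most $\mathrm{dist}(z,z')$ letters $l_i^{\pm1}$.
\end{lm}

\begin{proof}
The map $(z_1,z_2)\mapsto(|z_1|,|z_2|)$ from $\Lambda$ to $\mathbb Z^2$ with the $\ell^1$-metric does not increase distances. It sends $p_j$ and $p_j'$ into the union of the axes and the hook $\{\max(x,y)=\rho_j\}$. The active vertices of $p_j$ go to the points $(\rho_j,i)$ with $0<i<|r_j|$, so they lie on no other path. Together with $r_j(\bl)=1$, this gives (a) and shows that $g$ is well defined.

In (b) we may assume that $z$ is active and maps to $(\rho_j,i)$. Then $g(z)$ has length at most $\min(i,|r_j|-i)$. If $z'$ is active on $p_j$, the claim is clear. If $z'$ is active on $p_{j'}$ with $j'\ne j$, then the distance exceeds $|r_j|+|r_{j'}|$. If $z'$ is not active, there are three cases. When its image is on the horizontal axis, the distance is at least $i$. When its image is on the vertical axis or on another hook, the distance exceeds $|r_j|$. When its image is on the $j$-th hook at height at least $|r_j|$, the distance is at least $|r_j|-i$.
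\end{proof}

\subsection{The presentation}

Number the edges of all the paths computably by $i=1,2,\dots$. Let the $i$-th edge start at $z_i$ and have type $\tau_i$. Take a letter $s$ and, for each type $\tau$, two $12$-tuples of letters $\bb_\tau$ and $\bb'_\tau$. Put $\sigma_i=w_i(\bb_{\tau_i})$ and $\sigma_i'=w_i(\bb'_{\tau_i})$. Consider the following r.e.\ set of relations:
\begin{equation}\label{control}
\begin{array}{ll}
\sigma_i=s &\text{if $i$ is the first edge of a path},\\
\sigma_i'=\sigma_{i'} &\text{if $i'$ follows $i$ in a path},\\
\sigma_i'=\sigma_{i'}' &\text{if $i,i'$ are the last edges of $p_j,p_j'$ for some $j$}.
\end{array}
\end{equation}
Let $M$ be the finitely presented group given for these relations by property (H) of $\BB_{q^3}$. We regard $s$ and the entries of $\bb_\tau,\bb'_\tau$ as elements of $M$.

Let $\by=(y_i)$ be a copy of $\bt$. The group $P$ is the quotient of $M*\tilde\Lambda*F(\bt,\by)$ by (P1) and the following finitely many relations.
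\begin{itemize}
\item[(P2)] Every $y_i$ commutes with $a_1,b_1,a_2,b_2$.
\item[(P3)] $(\bb_\tau)^{y(\by)\lambda}=\bb'_\tau$ entrywise, for every type $\tau=(\lambda,y)$.
\item[(P4)] Every $y_it_i\iv$ commutes with $s$ and with all $t_j$. Every $t_i^{\,s}$ commutes with all $t_j$.
\end{itemize}
Its generators $x_1,\dots,x_r$ are the entries of $\bt$ and $\by$ and the generators of $\tilde\Lambda$ and $M$.

\begin{proof}[Proof of part 1]
By (P3), $\sigma_i^{y(\by)\lambda}=\sigma_i'$ for every edge $i$ of type $(\lambda,y)$. Following $p_j$ and $p_j'$ and using (\ref{control}) and (P2), we get
$$s^{\,r_j(\by)\gamma_{j,1}\gamma_{j,2}}=s^{\,\gamma_{j,2}\gamma_{j,1}} .$$
Since $\gamma_{j,1}$ and $\gamma_{j,2}$ commute in $\tilde\Lambda$, the element $r_j(\by)$ commutes with $s$. By (P4), $r_j(\by)$ is the product of $r_j(\bt)$ and an element commuting with $s$. Hence $r_j(\bt)=r_j(\bt)^s=r_j(\bt^s)$, and the last element commutes with all $t_i$ by (P4). Section \ref{central} completes the proof.
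\end{proof}

\subsection{The homomorphism $\pi$}

Let $\la c\ra$ be cyclic of order $q$. The group $\la c\ra\Wr T$ has exponent $q^3$. For $z\in\Lambda$ and a type $\tau=(\lambda,y)$ we define tuples in this group. If no edge of type $\tau$ starts at $z$, let $\bb_\tau(z)$ be the trivial tuple. Otherwise let $\bb_\tau(z)$ be the code of the sequence whose $i$-th term is $c$ if $(z_i,\tau_i)=(z,\tau)$, and $1$ if not. Put $\bb'_\tau(z)=\bb_\tau(z\lambda\iv)$. Put $s(1)=c$, and $s(z)=1$ for $z\ne1$.

By Lemma \ref{code}, $\sigma_i$ takes the value $c$ at the start of the $i$-th edge, and $\sigma_i'$ takes the value $c$ at its end. All their other values are trivial. So (\ref{control}) holds at every $z$.

Start with the countable group generated by all these values, apply (H2) once for each $z\in Z$, and take the union. We get a group $S$ of exponent $q^3$ and homomorphisms $M\to S$, one for each $z\in Z$, with the prescribed values on $s,\bb_\tau,\bb'_\tau$. For $z\notin Z$ all prescribed values are trivial, and we take the trivial homomorphism. Together these maps give a homomorphism
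$$M\to S^\Lambda\le U=S^\Lambda\rtimes\Lambda .$$
The group $U$ has exponent $q^4$. In it $\bb'_\tau=(\bb_\tau)^\lambda$.

Let $U$ act on $\Omega=\Lambda\times S$ by $(z,h)f\lambda=(z\lambda,hf(z))$, with base point $(1,1)$. Put $\Omega_0=\Lambda\times\{1\}$. We regard $g$ as a function on $\Omega$ supported on $\Omega_0$, so that $g\in K_1\Wr U$. Define
$$\pi(t_i)=l_i,\qquad \pi(y_i)=(l_i)_{\Omega_0},\qquad \pi(\lambda)=\lambda\ \ (\lambda\in\tilde\Lambda),\qquad \pi(h)=h^g\ \ (h\in M),$$
where elements of $\tilde\Lambda$ and $M$ on the right stand for their images in $U$.

\begin{proof}[Proof of part 2]
Relations (P1) and (P2) clearly hold. The element $s$ moves the base point and fixes the rest of $\Omega_0$. Since $g(1)=1$, we have $s^g=s$, and (P4) follows.

Let $\tau=(\lambda,y)$, and put $\hat y=y(\bl)_{\Omega_0}$. Write $g\hat y\lambda=f\lambda g$. Then $f$ is supported on $\Omega_0$, and $f(z,1)=g(z)y(\bl)g(z\lambda)\iv$. By Lemma \ref{gauge}(a), this value is trivial whenever an edge of type $\tau$ starts at $z$. For all other $z$ the entries of $\bb_\tau$ fix $(z,1)$. So they commute with $f$, and
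$$(\bb_\tau)^{g\hat y\lambda}=(\bb_\tau)^{\lambda g}=(\bb'_\tau)^g .$$
This is (P3). The statement about orders is clear from the definition of $\pi$.
\end{proof}

\begin{proof}[Proof of part 3]
Consider the first return $(v_1,v_2)$ of $(u_1,u_2)$ at $\omega\in\Omega$. It is computed along two closed paths from $\omega$. In total these have at most $B=q^4\beta$ steps labelled by letters $\pi(x_j)^{\pm1}$. By Lemma \ref{return}, the letters from $Y^{\pm1}$ contribute at most $\alpha$ factors. The steps behave as follows.
\begin{itemize}
\item A generator of $\tilde\Lambda$ moves the first coordinate by distance $1$, preserves $\Omega_0$, and contributes nothing.
\item A letter $\pi(t_i)^{\pm1}$, $\pi(y_i)^{\pm1}$ or a letter from $Y^{\pm1}$ does not move the point. It contributes at most one letter, and only on $\Omega_0$.
\item A generator of $M$ preserves the first coordinate $z$, and moves the point only if $z\in Z$. It contributes $g(z)\iv$ on leaving $\Omega_0$, $g(z)$ on entering $\Omega_0$, and nothing otherwise.
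\end{itemize}
An excursion outside $\Omega_0$ therefore contributes $g(z)\iv g(z')$ with $z,z'\in Z$. By Lemma \ref{gauge}(b), the length of this element is at most the number of steps in the excursion. So if $\omega\in\Omega_0$, the pair $(v_1,v_2)$ involves at most $B$ letters $l_i^{\pm1}$.

If $\omega\notin\Omega_0$, then each $v_j$ is trivial or has the form $g(z)v_j'g(z')\iv$, where $v_1',v_2'$ together involve at most $B$ letters $l_i^{\pm1}$. The vertices $z,z'\in Z$ that occur here, at most four of them, are within distance $B$ of each other. Let $z_*$ be one of them. After conjugating both $v_j$ by $g(z_*)$ we have at most $5B$ letters $l_i^{\pm1}$, again by Lemma \ref{gauge}(b).

Now take first returns of the resulting pair in $K_1=K\Wr A$. Each step labelled by $l_i^{\pm1}$ contributes at most one letter $k_j^{\pm1}$. So these first returns consist of at most $5q^5\beta$ letters $k_j^{\pm1}$ and at most $\alpha$ letters from $Y^{\pm1}$. Two applications of Lemma \ref{return} finish the proof.
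\end{proof}

\section{Classes closed under Higman embeddings}

\subsection{Product varieties}

\begin{prop}\label{HV}
For every variety $\VV$, the variety $\VV\BB_n$ has property {\rm(H)}.
\end{prop}

\begin{proof}
Given $R$, let $Q$ and $(\hat\xi_i)$ be the group and the sequence provided by property (H) of $\BB_n$. The group
$$\Phi=\la\xi_1,\xi_2,\dots\mid R\ra*Q$$
is recursively presented. It retracts onto $Q$ by $\xi_i\mapsto\hat\xi_i$, so $\Phi=\mathcal N\rtimes Q$. Enumerate the words $\nu_1,\nu_2,\dots$ that represent elements of $\mathcal N$. Let $p$ range over the generators of $Q$ and their inverses. Take $12$-tuples of letters $\bx$ and $\bx_p$, and consider the r.e.\ set of relations
\begin{equation}\label{table}
\begin{array}{ll}
w_i(\bx)w_j(\bx)=w_k(\bx)&\text{whenever }\nu_i\nu_j=\nu_k\text{ in }\Phi,\\
w_i(\bx_p)=w_j(\bx)&\text{whenever }\nu_i^{\,p}=\nu_j\text{ in }\Phi .
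\end{array}
\end{equation}
Let $P_0$ and $U$ be given by Proposition \ref{machine} for these relations. Let $P$ be the quotient of $P_0*Q$ by the finitely many relations $\bx^p=\bx_p$. The map $\nu_i\mapsto w_i(\bx)$ and the natural map $Q\to P$ define a homomorphism $\Phi\to P$. The images $\bar\xi_i$ of $\xi_i=(\xi_i\hat\xi_i\iv)\hat\xi_i$ are given by computable words, and they satisfy (H1).

Now let $L\in\VV\BB_n$ and $(k_i)$ be as in (H2). There are a group $\bar L\ge L/L^n$ of exponent $n$ and a homomorphism $Q\to\bar L$ with $\hat\xi_i\mapsto k_iL^n$. By the Krasner--Kaloujnine theorem \cite{KK}, $L$ embeds in $N\rtimes\bar L$, compatibly with the maps to $\bar L$, where $N\in\VV$ is a Cartesian power of $L^n$. We obtain a homomorphism $\Phi\to N\rtimes\bar L$ that takes $\xi_i$ to $k_i$ and $\mathcal N$ into $N$. Let $\bc$ be the code, in $N\Wr T$, of the sequence of images of the $\nu_i$.

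The group $\bar L$ acts on $N\Wr T$ and on
$$L_1=((N\Wr T)\Wr A)\Wr U$$
through its action on $N$, fixing $T$, $A$ and $U$. The tuples $\bc$ and $\bc^p$ satisfy (\ref{table}). So Proposition \ref{machine}(2) gives a homomorphism $P_0\to L_1$, and it extends to $P\to L_1\rtimes\bar L$. The last group contains $N\rtimes\bar L\ge L$, and $\bar\xi_i\mapsto k_i$. It is an extension of a Cartesian power of $N$ by $((T\Wr A)\Wr U)\times\bar L$, which has exponent $q^2\cdot q\cdot q^4=n$. Let $L^+$ be its subgroup generated by $L$ and the image of $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
Enumerate all recursive presentations, add the identities of $\WW$ to each of them, and let $L$ be the direct sum of the resulting groups. Then $L$ is recursively presented, lies in $\WW$, and contains every recursively presented group of $\WW$. Apply property (H) to the relators of $L$. By (H1) there is a homomorphism $L\to P$. By (H2) it remains injective in the largest quotient of $P$ lying in $\WW$. This quotient is finitely generated and recursively presented.
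\end{proof}

\subsection{The extension property}

A \emph{marked group} is a countable group with a distinguished generating set that contains $1$. The elements of this set are called marked. A class $\CC$ of marked groups is \emph{recursive} if there is an r.e.\ set $R_\CC$ of words in $\xi_1,\xi_2,\dots$ such that $H\in\CC$ exactly when all sequences of marked elements of $H$ satisfy $R_\CC$. We may assume that $R_\CC$ is closed under replacing variables by variables or by $1$. Then any sequence satisfying $R_\CC$ generates a group from $\CC$.

We say that $\CC$ has \emph{property} (E) if there are a number $d$ and a computable sequence of words $\mathsf w_i(x_1,\dots,x_d)$ such that the following holds. For every r.e.\ set $R$ of words in $\xi_1,\xi_2,\dots$ there is a finitely presented group $P=\la x_1,\dots,x_r\ra$, $r\ge d$, such that:
\begin{itemize}
\item[(E1)] the sequence $(\mathsf w_i)$ satisfies $R$ in $P$;
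\item[(E2)] if $H\in\CC$ and a sequence $(h_i)$ of marked elements satisfies $R$, then there are a group $H^+\in\CC$ containing $H$ and a homomorphism $P\to H^+$ with $\mathsf w_i\mapsto h_i$. Moreover, the marked elements of $H$ and the images of all $x_j$ are marked in $H^+$.
\end{itemize}
It is important here that the words $\mathsf w_i$ do not depend on $R$.

\begin{lm}\label{EV}
The marked groups of a suitable variety form a recursive class with property {\rm(E)}.
\end{lm}

\begin{proof}
The class is recursive because the identities of the variety are r.e. By Lemma \ref{HB} or Proposition \ref{HV}, the variety has property (H). Apply (H) to the empty set. This gives a group with generators $x_1,\dots,x_d$ and words $\mathsf w_i$. Given $R$, apply (H) to the set $\{u(\mathsf w_1,\mathsf w_2,\dots):u\in R\}$ of words in $x_1,\dots,x_d$. This gives $P$, and we include $x_1,\dots,x_d$ among its generators. Two successive applications of (H2) give $H^+$, in which we mark all elements.
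\end{proof}

\subsection{Groups dominated by $K$}

Let $K=\la\kappa_1,\dots,\kappa_k\ra$ be recursively presented. We write $\CC_K$ for the class of marked groups that satisfy the following two conditions.
\begin{itemize}
\item[(D1)] $y^n=1$ for every marked element $y$.
\item[(D2)] Let $u_1,u_2$ be words in marked elements, of total length at most $l$. Let $m_1,m_2$ be positive multiples of $n^{l+1}$. If a word $W$ vanishes on all pairs of elements of $K$ of length at most $2l(m_1+m_2)$, then $W(u_1^{m_1},u_2^{m_2})=1$.
\end{itemize}
Balls in $K$ are finite and $K$ is recursively presented, so $\CC_K$ is a recursive class.

\begin{lm}\label{dom}
Every group in $\CC_K$ is dominated by $K$, and $K$ is a subgroup of a group in $\CC_K$.
\end{lm}

\begin{proof}
In (D2) take $m_1=m_2=n^{l+1}$, and let $X$ be the ball that appears there. The relations of the two coordinate projections in $K^{X\times X}$ are exactly the words $W$ allowed in (D2). So the subgroup generated by these projections maps onto $\la u_1^{m_1},u_2^{m_2}\ra$.

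Now consider the subgroup of $K\Wr T$ marked by $1$ and the code of the sequence $\kappa_1,\dots,\kappa_k,1,1,\dots$. It contains $K$ by Lemma \ref{code}, and it satisfies (D1). For $u_j,m_j$ as in (D2), the element $u_j^{m_j}$ is a function whose values have length at most $2lm_j$ in $K$. This gives (D2).
\end{proof}

\begin{prop}\label{ED}
The class $\CC_K$ has property {\rm(E)}.
\end{prop}

\begin{proof}
Take $d=12$ and $\mathsf w_i=w_i$. Given $R$, let $P$ be given by Proposition \ref{machine} for the set $\{u(w_1,w_2,\dots):u\in R\}$. Then (E1) holds. Let $H$ and $(h_i)$ be as in (E2), and let $Y$ be the marked set of $H$. The code $\bc$ of $(h_i)$ gives a homomorphism
$$\pi:P\to((H\Wr T)\Wr A)\Wr U$$
with $\pi(w_i)=h_i$. Let $H^+$ be the subgroup generated and marked by $Y$ and the elements $\pi(x_j)$. Condition (D1) holds by Proposition \ref{machine}(2).

Let $u_1,u_2,l,m_1,m_2,W$ be as in (D2). Suppose that $u_1,u_2$ consist of $\alpha$ letters from $Y^{\pm1}$ and $\beta$ other letters. If $\beta=0$ we use (D2) for $H$. So let $\beta\ge1$, and hence $\alpha\le l-1$.

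Apply Proposition \ref{machine}(3), and then Lemma \ref{return} in $H\Wr T$. It remains to prove
\begin{equation}\label{goal}
W(v_1^{m_1'},v_2^{m_2'})=1
\end{equation}
in the following situation. The numbers $m_j'\le m_j$ are positive multiples of $n^l$. The elements $v_1,v_2\in H$ are computed along two paths in $A\times A$ from a common point. In total these paths have $B\le5n\beta$ steps labelled by entries of $\bc$ or their inverses, and they collect at most $\alpha$ factors from letters in $Y^{\pm1}$.

A step moves the first coordinate by distance at most $1$. A step $t^{f_s}$ from $\omega$ contributes $f_s(\omega)\iv f_s(\omega t)$, so it collects letters $h_i^{\pm1}$ only at points with first coordinate $\zeta_i$, $i\ge1$. The letters from $Y^{\pm1}$ contribute only at the base point, whose first coordinate is $\zeta_0$. There are three cases.

{\bf Case 1.} All letters are collected over $\zeta_0$. Then $v_1,v_2$ have total length at most $\alpha\le l-1$, and (\ref{goal}) follows from (D2) for $H$.

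{\bf Case 2.} All letters are collected over one $\zeta_i$ with $i\ge1$. Then $v_1,v_2\in\la h_i\ra$. Since $n$ divides $m_j'$, we have $v_j^{m_j'}=1$.

{\bf Case 3.} Letters are collected over at least two of the $\zeta_i$. Then $B>D$. Split the letters of each path into maximal runs collected over the same $\zeta_i$. Consecutive runs are more than $D$ steps apart, so there are at most $B/D+2\le3B/D$ runs in total. A run over $\zeta_i$ with $i\ge1$ is a power of $h_i$, and by (D1) it has length at most $n$. Hence the total length of $v_1,v_2$ is at most
$$\alpha+15n^2\beta/D<\alpha+\beta\le l .$$
Again (\ref{goal}) follows from (D2) for $H$, with $l-1$ in place of $l$.
\end{proof}

\section{Proof of Theorem \ref{quot}}

In Sections 5.1 and 5.2, $\CC$ is a recursive class with property (E), and $K$ is a finitely generated recursively presented subgroup of some $H_0\in\CC$. Write the generators of $K$ as words in marked elements $y_1,\dots,y_m$ of $H_0$. Let $R_K$ be the set of relators of $K$, rewritten accordingly in the variables $\xi_1,\dots,\xi_m$.

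\subsection{The cyclic quotient}

\begin{prop}\label{cyc}
The group $K$ embeds in the base of a finitely presented ascending HNN extension of a finitely generated group from $\CC$.
\end{prop}

\begin{proof}
Apply (E) to $R=R_\CC\cup R_K$. As in \cite[Section 1.2]{OS}, put
$$G=\la P,t\mid x_j^{\,t}=\mathsf w_{m+j},\ j=1,\dots,r\ra .$$
Let $H$ be the image of $P$ in $G$. Then $H^t\le H$, and $G$ is the corresponding ascending HNN extension of $H$. The group $H\cong H^t$ is generated by terms of a sequence satisfying $R_\CC$, so $H\in\CC$. Since $R_K\subseteq R$, there is a homomorphism $K\to H$. We have to show that it is injective.

Let $\pi_0:P\to H_0$ be trivial. Given $\pi_k:P\to H_k$, apply (E2) to the sequence
$$y_1,\dots,y_m,\ \pi_k(x_1),\dots,\pi_k(x_r),\ 1,1,\dots$$
to get $H_{k+1}\ge H_k$ and $\pi_{k+1}:P\to H_{k+1}$. Let $\Delta$ be the group of all sequences in $\bigcup_kH_k$, modulo finitely supported sequences. Map $P$ to $\Delta$ by $x\mapsto(\pi_k(x))_k$. The image of $\mathsf w_{m+j}$ is the shift of the image of $x_j$. So this map extends to $G\to\Delta\rtimes\mathbb Z$, where $\mathbb Z$ acts by the shift. On $K$ it is the embedding by constant sequences.
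\end{proof}

\subsection{The quotient $\Pi\times\Pi$}

Let $\Pi$ be finitely presented and non-amenable. Let $\Sigma\ni1$ be a finite symmetric generating set of $\Pi$.

\begin{lm}\label{height}
There are a bounded function $f:\Pi\to(0,\infty)$, a finite set $S\subset\Pi$, and subsets $c(p)\subseteq S$ for $p\in\Pi$, such that $c(p)\cap c(p')\ne\emptyset$ for all $p,p'$, and
$$f(ps)f(p'\sigma)\le\tfrac12f(p)f(p')\qquad(p,p'\in\Pi,\ s\in c(p),\ \sigma\in\Sigma).$$
\end{lm}

\begin{proof}
Let $\nu$ be the uniform probability measure on $\Sigma$. By Kesten's theorem \cite{Ke} there is $\rho<1$ with $\nu^{*k}(p)\le\rho^k$ for all $k$ and $p$. Choose $\theta\in(\rho,1)$ and put $f(p)=\sum_{k\ge0}\theta^{-k}\nu^{*k}(p)$. This function is positive and bounded, and $\sum_\sigma\nu(\sigma)f(p\sigma)\le\theta f(p)$. Hence
$$f(p\sigma)\le|\Sigma|f(p)\qquad\text{and}\qquad\sum_s\nu^{*k}(s)f(ps)\le\theta^kf(p).$$
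Fix $k$ with $4|\Sigma|\theta^k<1$. Let $S=\Sigma^k$ and $c(p)=\{s\in S:f(ps)\le f(p)/(2|\Sigma|)\}$. By Markov's inequality, $\nu^{*k}(c(p))>1/2$ for every $p$.
\end{proof}

\begin{prop}\label{prod}
There is a finitely presented group $N\rtimes(\Pi\times\Pi)$ such that $K\le N$ and every finitely generated subgroup of $N$ is a section of a finite direct product of groups from $\CC$.
\end{prop}

The rest of Section 5.2 is the proof. Put $\Gamma=\Pi\times\Pi$. The finitely many sets $c(p)$ are called \emph{colours}. A \emph{move} is a quadruple $\mu=(i,c,s,\sigma)$, where $i\in\{1,2\}$, $c$ is a colour, $s\in c$ and $\sigma\in\Sigma$. Put $\bar\mu=(s,\sigma)\in\Gamma$ if $i=1$, and $\bar\mu=(\sigma,s)$ if $i=2$.

\medskip
{\bf The presentation.} Rename the variables $\xi_{m+1},\xi_{m+2},\dots$ computably as $\xi_{\mu,j}$, where $\mu$ is a move and $j\ge1$. Rename the words $\mathsf w_{m+1},\mathsf w_{m+2},\dots$ in the same way. For a word $u$ in $x_1,x_2,\dots$ put
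$$u_\mu=u(\mathsf w_{\mu,1},\mathsf w_{\mu,2},\dots).$$
This is a word in $x_1,\dots,x_d$.

We define \emph{separated quadruples} $(u,\mu,u',\mu')$ recursively. In all of them $\mu=(2,c,s,\sigma)$ and $\mu'=(2,c',s,\sigma')$ have the same $s$. Such a quadruple is separated if either $c\ne c'$, or $(u,u')$ is a separated pair. A \emph{separated pair} is a pair $(u_\mu,u'_{\mu'})$ coming from a separated quadruple. Let $R$ consist of $R_\CC$, $R_K$, and the commutators
\begin{equation}\label{comm}
[\,u(\xi_{\mu,1},\xi_{\mu,2},\dots),\ u'(\xi_{\mu',1},\xi_{\mu',2},\dots)\,]
\end{equation}
for all separated quadruples. This set is r.e. Let $P=\la x_1,\dots,x_r\ra$ be given by (E). The two words of a separated pair commute in $P$.

The group $N$ is generated by $r$-tuples $\bx_v=(x_{j,v})$ and $\bx_v^{i,c}=(x_{j,v}^{i,c})$, where $v\in\Gamma$, $i\in\{1,2\}$ and $c$ is a colour. Its defining relations are the following.
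\begin{itemize}
\item[(N1)] Every $\bx_v$ satisfies the defining relations of $P$.
\item[(N2)] For $c\ne c'$ the entries of $\bx_v^{i,c}$ commute with those of $\bx_v^{i,c'}$, and $x_{j,v}=\prod_cx_{j,v}^{i,c}$.
\item[(N3)] $x_{j,v}^{i,c}=\mathsf w_{\mu,j}(\bx_{v\bar\mu})$ for every move $\mu=(i,c,s,\sigma)$ and every $j\le r$.
\end{itemize}
The group $\Gamma$ acts on $N$ by left multiplication of the subscripts $v$. It has finitely many orbits on these generators and relations, and it is finitely presented. Hence $N\rtimes\Gamma$ is finitely presented.

\begin{lm}\label{row}
Let $v,v'\in\Gamma$ have the same second coordinate, and let $c\ne c'$. Then the entries of $\bx_v^{2,c}$ commute with those of $\bx_{v'}^{2,c'}$.
\end{lm}

\begin{proof}
We first show that $u(\bx_v)$ commutes with $u'(\bx_{v'})$ for every separated pair $(u,u')$. We use induction on the distance between the first coordinates of $v$ and $v'$. If $v=v'$, this follows from (N1). Otherwise choose $\sigma\in\Sigma$ that moves the first coordinate of $v$ closer to that of $v'$. By (N2),
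$$u(\bx_v)=\prod_{c_1}u(\bx_v^{2,c_1}),\qquad u'(\bx_{v'})=\prod_{c_2}u'(\bx_{v'}^{2,c_2}).$$
Given $c_1,c_2$, choose $s\in c_1\cap c_2$, and put $\mu=(2,c_1,s,\sigma)$ and $\mu'=(2,c_2,s,1)$. By (N3), the corresponding factors equal $u_\mu(\bx_{v\bar\mu})$ and $u'_{\mu'}(\bx_{v'\bar\mu'})$. The pair $(u_\mu,u'_{\mu'})$ is separated. The vertices $v\bar\mu$ and $v'\bar\mu'$ have equal second coordinates and closer first coordinates. So these factors commute by induction.

Now choose $s\in c\cap c'$, and put $\mu=(2,c,s,1)$ and $\mu'=(2,c',s,1)$. The pair $((x_j)_\mu,(x_{j'})_{\mu'})$ is separated. By (N3), its values at $\bx_{v\bar\mu}$ and $\bx_{v'\bar\mu'}$ are $x_{j,v}^{2,c}$ and $x_{j',v'}^{2,c'}$.
\end{proof}

\begin{lm}
Every finitely generated subgroup of $N$ is a section of a finite direct product of groups from $\CC$.
\end{lm}

\begin{proof}
Let $\mathcal S$ be the class of such sections. It is closed under subgroups, quotients and finite direct products. Let $N_k(p')$ be the subgroup generated by the tuples $\bx_{(p,p')}$ with $|p|\le k$.

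By (N3), the tuples $\bx_v$ generate $N$. By (N2) and (N3) with $i=1$, for any fixed $\sigma\in\Sigma$ the entries of $\bx_{(p,p')}$ are words in the tuples $\bx_{(ps,p'\sigma)}$, $s\in S$. Induction on $|p'|$ now shows that $N=\bigcup_kN_k(1)$. So it is enough to prove that $N_k(p')\in\mathcal S$ for all $k$ and $p'$.

Let $N_k^c(p')$ be generated by the tuples $\bx_{(p,p')}^{2,c}$ with $|p|\le k$. By Lemma \ref{row} these subgroups commute for different $c$, and by (N2) their product contains $N_k(p')$. So it suffices to show that each of them lies in $\mathcal S$. We use induction on $k$. By (N3), $N_0^c(p')$ is generated by terms of a sequence satisfying $R_\CC$, so it lies in $\CC$. For $k\ge1$ fix $s\in c$. For each $p$ with $|p|\le k$ there is $\sigma\in\Sigma$ with $|p\sigma|\le k-1$. Hence $N_k^c(p')\le N_{k-1}(p's)$ by (N3).
\end{proof}

\begin{lm}
The group $K$ embeds in $N$.
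\end{lm}

\begin{proof}
By (N1) and (E1), sending $y_i$ to $\mathsf w_i(\bx_v)$ for a fixed $v$ defines a homomorphism $K\to N$. We shall satisfy (N1)--(N3) in an overgroup of $H_0$ in such a way that $\mathsf w_i(\bx_v)=y_i$ for $i\le m$. This proves injectivity.

Call a move $\mu=(i,c,s,\sigma)$ \emph{allowed} at $v=(p_1,p_2)$ if $c=c(p_i)$. In this case call $v$ a \emph{predecessor} of $v\bar\mu$. Every vertex has finitely many predecessors. The positive bounded function $f(p_1)f(p_2)$ is at least twice as large at a predecessor, by Lemma \ref{height}. So we can enumerate $\Gamma$ in such a way that every vertex comes after its predecessors.

Going through this enumeration, we build an ascending chain of groups in $\CC$ starting with $H_0$, together with marked tuples $\bx_v$. Put $x_{j,v}=1$ for $j>r$. When we reach a vertex $v$, define
$$h_{v,\mu,j}=\begin{cases}x_{j,\,v\bar\mu\iv}&\text{if $\mu$ is allowed at $v\bar\mu\iv$},\\ 1&\text{otherwise}.\end{cases}$$
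We want to apply (E2) to the sequence formed by $y_1,\dots,y_m$ and the $h_{v,\mu,j}$. This yields a marked tuple $\bx_v$ that satisfies the relations of $P$ and
\begin{equation}\label{slots}
\mathsf w_i(\bx_v)=y_i\quad(i\le m),\qquad \mathsf w_{\mu,j}(\bx_v)=h_{v,\mu,j}.
\end{equation}
The sequence consists of marked elements and satisfies $R_\CC\cup R_K$. It remains to check (\ref{comm}).

We claim the following. Let $v_1,v_2$ be vertices, not later than $v$, with the same second coordinate, and let $(u,\mu,u',\mu')$ be separated. Then at least one of the elements
$$u(h_{v_1,\mu,1},h_{v_1,\mu,2},\dots),\qquad u'(h_{v_2,\mu',1},h_{v_2,\mu',2},\dots)$$
is trivial. The case $v_1=v_2=v$ gives (\ref{comm}).

We prove the claim by induction on the number of steps needed to generate the quadruple. Put $v_1'=v_1\bar\mu\iv$ and $v_2'=v_2(\bar\mu')\iv$. These vertices have the same second coordinate. If $\mu$ is not allowed at $v_1'$, or $\mu'$ is not allowed at $v_2'$, the claim is clear. Otherwise $\mu$ and $\mu'$ have the same colour, so $(u,u')$ is a separated pair coming from a quadruple generated earlier. The vertices $v_1',v_2'$ come before $v$, and our two elements are $u(\bx_{v_1'})$ and $u'(\bx_{v_2'})$. By (\ref{slots}) at these vertices and the induction hypothesis, one of them is trivial.

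So the construction can be continued through all of $\Gamma$. In the union of the chain, for $v=(p_1,p_2)$, let $\bx_v^{i,c}$ be $\bx_v$ if $c=c(p_i)$, and the trivial tuple otherwise. Then (N1) and (N2) hold, and (N3) follows from (\ref{slots}).
\end{proof}

Proposition \ref{prod} is proved.

\subsection{End of the proof}

For part 1 of Theorem \ref{quot} take $\CC=\CC_K$. This is possible by Lemma \ref{dom} and Proposition \ref{ED}. For part 2 let $\CC$ consist of the marked groups in $\WW$, as in Lemma \ref{EV}, and take $H_0=K$.

If $\Gamma=\mathbb Z$, apply Proposition \ref{cyc}, and let $N$ be the ascending union of the conjugates of the base group. If $\Gamma=\Pi\times\Pi$, apply Proposition \ref{prod}. In both cases every finitely generated subgroup of $N$ is a section of a finite direct product of groups from $\CC$. Being dominated by $K$ and belonging to $\WW$ are both preserved by sections and finite direct products, and both can be checked on finitely generated subgroups. Hence $N$ has the required property. \qed

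\end{document}
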